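\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cf}{circ}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\wh}{\widehat}

\title{Circumference, toughness, and shortness exponents of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pineda-Villavicencio recently constructed, for all $r\ge d\ge4$, simplicial
$d$-polytopes of connectivity $r$ with $n$ vertices, toughness $O(n^{-1/2})$,
and circumference $O(n^{1/2})$. We improve this construction and prove lower
bounds for both parameters. Put $k=\lfloor d/2\rfloor$. The least toughness of
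such a polytope is $(\gamma+o(1))n^{1/k-1}$ for an explicit
$\gamma=\gamma(d,r)$, and our extremal examples have circumference
$O(n^{1/k})$.

In the other direction, there is an absolute constant $\kappa$ such that every
simplicial $d$-polytope with $n$ vertices has a cycle of length at least
$\frac12n^{1/(k+\kappa)}$, and every $d$-polytope with $n$ vertices has one of
length at least $\frac12n^{1/(\kappa k)}$. Hence the shortness exponent of
$d$-polytopes is positive in every dimension. For simplicial $d$-polytopes of
any prescribed connectivity it equals $2/d+O(1/d^2)$.
\end{abstract}

\maketitle

\section{Introduction}

Graphs in this paper are finite and simple, and polytopes are convex. We write
$G(P)$ for the graph of a polytope $P$ and attribute the properties of $G(P)$
to $P$. For a graph $G$ with vertex set $\V(G)$, let $c(G)$ be its number of
components and $\lambda(G)$ the number of vertices on a longest path. The
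\emph{circumference} $\cf(G)$ is the length of a longest cycle; we set
$\cf(G)=1$ for a forest. The \emph{toughness} $\tau(G)$ is the minimum of
$|X|/c(G-X)$ over all vertex sets $X$ with $c(G-X)\ge2$. The \emph{shortness
exponent} \cite{GruWal73} of a family $\mathcal G$ of graphs is
\[
 \sigma(\mathcal G):=\liminf_{G\in\mathcal G,\ |\V(G)|\to\infty}
 \frac{\log\cf(G)}{\log|\V(G)|}.
\]
Let $\mathcal P_d$ be the family of graphs of $d$-polytopes, and
$\mathcal S_{d,r}$ that of simplicial $d$-polytopes of connectivity
exactly~$r$.

Dimension three is well understood. Moon and Moser \cite{MooMos63} and Chen and
Yu \cite{CheYu02} showed that $\sigma(\mathcal P_3)=\log_32$, while Tutte
\cite{Tut56} showed that $4$-connectivity forces a hamiltonian cycle. Answering
a question of Mohar, Pineda-Villavicencio proved that no amount of connectivity
does so in higher dimensions.

\begin{theorem}[Pineda-Villavicencio 2026, \cite{Pin26}]\label{thm:old}
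Fix $r\ge d\ge4$. For infinitely many $n$ there is a simplicial $d$-polytope
with $n$ vertices and connectivity exactly $r$ in which all but
\[
 (2+o(1))\sqrt{(r-d+1)n/(d-3)}
\]
vertices form an independent set of vertices of degree $r$.
\end{theorem}

These polytopes have toughness $O(n^{-1/2})$ and show that
$\sigma(\mathcal S_{d,r})\le1/2$. This leaves the extremal problems open.

\begin{question}\label{q:main}
Fix $r\ge d\ge4$.
\begin{enumerate}[\rm (i)]
\item How small can the toughness of an $n$-vertex graph in
$\mathcal S_{d,r}$ be?
\item How small is $\sigma(\mathcal S_{d,r})$? In particular, is it positive?
\end{enumerate}
\end{question}

From now on we put
\[
 k:=\lfloor d/2\rfloor,\qquad
 \gamma:=\left(\frac{(r-d+1)\,k!}{d-2k+1}\right)^{1/k}.
\]
Our first result is the asymptotically optimal form of Theorem~\ref{thm:old},
and it answers Question~\ref{q:main}(i).

\begin{theorem}\label{thm:tough}
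Fix $r\ge d\ge4$. For every sufficiently large $n$ there is a simplicial
$d$-polytope $P$ with $n$ vertices, and a partition $S\cup T$ of its vertices
with $|S|=(\gamma+o(1))n^{1/k}$, such that
\begin{enumerate}[\rm (i)]
\item the connectivity of $P$ is exactly $r$;
\item $T$ is independent and consists of vertices of degree $r$; and
\item $\tau(G(P))\le(\gamma+o(1))n^{1/k-1}$.
\end{enumerate}
Conversely, every $r$-connected simplicial $d$-polytope with $n$ vertices has
toughness at least $(\gamma-o(1))n^{1/k-1}$.
\end{theorem}

Compared with Theorem~\ref{thm:old}, the set $S$ is smaller by a factor
$\sqrt2$ when $d=4,5$, and by a power of $n$ when $d\ge6$. Our main result says
that no construction can have much shorter cycles.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa$ such that the following hold for every
$d\ge4$ and every $d$-polytope $P$ with $n$ vertices.
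\begin{enumerate}[\rm (i)]
\item If $P$ is simplicial, then $\cf(G(P))\ge\frac12n^{1/(k+\kappa)}$.
\item In general, $\cf(G(P))\ge\frac12n^{1/(\kappa k)}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:shortness}
For all $r\ge d\ge4$,
\[
 \frac1{\lfloor d/2\rfloor+\kappa}\le\sigma(\mathcal S_{d,r})
 \le\frac1{\lfloor d/2\rfloor}
 \qquad\text{and}\qquad
 \frac1{\kappa\lfloor d/2\rfloor}\le\sigma(\mathcal P_d)
 \le\frac1{\lfloor d/2\rfloor}.
\]
In particular, $\sigma(\mathcal S_{d,r})=2/d+O(1/d^2)$ uniformly in $r$, and
$\sigma(\mathcal P_d)=\Theta(1/d)$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:shortness} from
Theorems~\ref{thm:tough} and~\ref{thm:main}]
In the polytopes of Theorem~\ref{thm:tough}, no two vertices of $T$ are
consecutive on a path. Paths and cycles therefore have at most
$2|S|+1=O(n^{1/k})$ vertices, which gives the upper bounds.
Theorem~\ref{thm:main} gives the lower bounds.
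\end{proof}

Our value of $\kappa$ is large, so for small $d$ the lower bounds give little
more than positivity. We do not determine $\sigma(\mathcal S_{d,r})$ exactly
for any $d\ge4$.

\subsection{Existing results on cycles and separators in polytopes}

Moon and Moser \cite{MooMos63} proved that
$\sigma(\mathcal S_{d,d})\le\log_d2$. This exceeds $1/k$ for $d\ge6$. For
$d=5$ it is less than $1/k$, so $\kappa$ cannot be omitted from
Theorem~\ref{thm:main}(i).

For $r=d$, Theorem~\ref{thm:tough} is essentially due to Klee \cite{Kle64}. He
bounded $c(G(P)-X)$ by the largest number of facets of a $d$-polytope with
$|X|$ vertices, and Kleetopes of cyclic polytopes attain this bound. The upper
bound on $\sigma(\mathcal P_d)$ is thus classical. The same Kleetopes give
spheres with large independent sets \cite{ChuNev21}, and De Loera, Fang, Lu,
Wei, and Zheng \cite{DeL26} recently showed that the largest independence
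number of a simplicial $(d-1)$-sphere is $n-\Theta(n^{1/k})$. These examples
all have connectivity $d$. Our proof of Theorem~\ref{thm:tough} adapts both
halves of Klee's argument to arbitrary $r$.

We know of no earlier polynomial lower bound for the circumference of all
$d$-polytopes, or of all simplicial ones, in any dimension $d\ge4$. Such bounds
are known for $3$-connected graphs that are planar \cite{CheYu02} or have
bounded degree \cite{JacWor93}. Segal and Verstraete \cite{SegVer26} recently
proved one for $15$-tough graphs. Polytopes need satisfy none of these
hypotheses. Moreover, \cite{SegVer26} contains graphs of toughness greater than
one and circumference $O(\log^2n)$, so $3$-connectivity and Klee's bound
together do not imply Theorem~\ref{thm:main}.

Section~\ref{sec:prelim} collects our tools. We prove Theorem~\ref{thm:tough}
in Section~\ref{sec:tough} and Theorem~\ref{thm:main} in
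Section~\ref{sec:main}. One estimate, needed only for the sharper exponent in
the simplicial case, is proved in Appendix~\ref{app:deg}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Polytopes}

We identify a face with its vertex set. The empty set counts as a face, and the
polytope itself does not. A facet is \emph{visible} from a point if its
hyperplane strictly separates that point from the interior of the polytope. We
use the following standard facts about a $d$-polytope $P$; see \cite{Gru03},
and \cite{McM70} for (P3).

\begin{enumerate}[(P1)]
\item The graph $G(P)$ is $d$-connected (Balinski's theorem). The vertices of
$P$ in an open halfspace induce a connected subgraph.
\item (Beneath--beyond.) Let $p\notin P$ lie on no facet hyperplane. The faces
of $\conv(P\cup\{p\})$ are the faces of $P$ that lie in a nonvisible facet, and
the pyramids with apex $p$ over the faces that lie in both a visible and a
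nonvisible facet.
\item (Upper bound theorem.) If $P$ has $m$ vertices, it has at most
$\binom{m-\lceil d/2\rceil}{k}+\binom{m-k-1}{\lceil d/2\rceil-1}$ facets.
\item (Pulling.) For each vertex $v$ there is a $d$-polytope, with the same
vertex labels, whose faces are the faces of $P$ avoiding $v$, together with the
pyramids with apex $v$ over those of them that lie in a facet containing $v$.
\end{enumerate}

Call a vertex \emph{free} if every face containing it is a pyramid with that
apex. By (P4), pulling $v$ makes $v$ free, keeps free vertices free, and keeps
every face that is a simplex. Each new face contains $v$ and is a subset of an
old face. Pulling does not change the faces of a simplicial polytope.

\subsection{Paths and cycles}

For a vertex set $D$, let $N(D)$ be the set of vertices outside $D$ with a
neighbour in $D$. A \emph{cell} is a nonempty vertex set $D$ that induces a
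connected subgraph and has $|N(D)|\le2$. The first lemma is a variant, with a
weaker constant, of a theorem of Bondy and Locke \cite{BonLoc81}.

\begin{lemma}\label{lem:eight}
Let $L$ be an $xy$-path in a graph that has three internally disjoint
$xy$-paths. Then the edges of $L$ are covered by eight cycles through $x$ and
$y$. In particular, $\lambda(R)\le9\cf(R)$ for every $3$-connected graph $R$.
\end{lemma}

\begin{proof}
Choose the three paths $F_1,F_2,F_3$ with as few edges outside $L$ as possible.
Two cycles cover their union $F$. The edges of $L$ outside $F$ form
\emph{rungs}: subpaths of $L$ that meet $F$ exactly in their ends.

No rung has both ends on one $F_i$. Otherwise the segment of $F_i$ between its
ends contains an edge outside $L$, since $L$ has no cycle, and replacing that
segment by the rung contradicts minimality. Similarly, two disjoint rungs
between $F_i$ and $F_j$ meet these paths in the same order. Otherwise we could
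exchange the tails of $F_i$ and $F_j$ along the two rungs and discard an edge
outside $L$.

Distribute the rungs between $F_i$ and $F_j$ alternately, in their order along
$L$, into two classes. The rungs of a class are disjoint, so an $xy$-path
zigzagging between $F_i$ and $F_j$ contains them all. The third path closes it
to a cycle. This accounts for six more cycles.
\end{proof}

\begin{lemma}\label{lem:ear}
Let $W$ be a vertex set meeting every cell of a graph $Q$, let $K$ be a
component of $Q-W$, and let $w\in N(K)$. Then some path from $w$ to another
vertex of $N(K)$ has its interior in $K$ and has at least $\lambda(K)/96$
interior vertices.
\end{lemma}

\begin{proof}
Put $\lambda:=\lambda(K)$. Go from $w$ through $K$ to a longest path of $K$,
and follow the longer part of that path to its end $v$. This gives a $wv$-path
with at least $\lambda/2$ edges. Since $W$ meets every cell, Menger's theorem
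gives three paths from $v$ to $W$ that share only $v$ and meet $W$ only at
their ends. The union of the four paths has at most four vertices in $W$. Join
a new vertex $z$ to these.

By Lemma~\ref{lem:eight}, the resulting graph has a cycle through $z$ with at
least $\lambda/16$ edges in $Q$. Deleting $z$ and cutting at $W$ leaves at most
three paths, each with nonempty interior in $K$. One of them has at least
$\lambda/48$ edges. If $w$ is an end of it, we are done. Otherwise go from $w$
through $K$ to its interior and follow its longer part.
\end{proof}

The next two lemmas are folklore.

\begin{lemma}\label{lem:chords}
Suppose that $t$ disjoint paths meet a path $L$ exactly in their two ends, and
that each has at least $\ell>0$ interior vertices. Then their union with $L$
contains a path with at least $t^{1/3}\ell$ vertices.
\end{lemma}

\begin{proof}
Each path spans an interval of $L$. If at least $t^{1/3}$ of the intervals are
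disjoint, replace them by their paths. Otherwise more than $t^{2/3}$ intervals
share an edge. By the Erd\H os--Szekeres theorem, at least $t^{1/3}$ of these
have their right ends ordered monotonically with respect to their left ends. A
zigzag passes through all the corresponding paths.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $x_1,\dots,x_t$ be nonroot leaves of a rooted tree of maximum degree at
most three. Let $A_1,\dots,A_t$ be disjoint paths, where $A_i$ starts at the
neighbour of $x_i$ and runs towards the root. Then there are
$\lfloor t/2\rfloor$ disjoint paths, each joining two leaves $x_i,x_j$ and
containing $A_i$ or $A_j$.
\end{lemma}

\begin{proof}
Choose $\lfloor t/2\rfloor$ disjoint pairs of these leaves with least total
distance. Their paths are edge-disjoint, and hence disjoint by the degree
bound. On the $x_ix_j$-path, the vertex nearest the root is missed by one of
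$A_i,A_j$. That one lies in the path.
\end{proof}

\subsection{Reductions and hierarchies of cells}

A family of cells is \emph{separated} if its members are disjoint and no edge
joins two of them. A \emph{reduction} of a graph $G$ is obtained by deleting
the cells of a separated family and, for each deleted cell with two neighbours,
making these neighbours adjacent. Let $\Gamma$ be a reduction of $G$. The
following are immediate.

\begin{enumerate}[(R1)]
\item Expanding new edges into paths through the deleted cells gives a
subdivision of $\Gamma$ in $G$. So $\lambda(\Gamma)\le\lambda(G)$ and
$\cf(\Gamma)\le\cf(G)$. Conversely, the vertices of $\Gamma$ on a path of $G$
form a path of $\Gamma$.
\item For a cell $D$ of $\Gamma$, let $\wh D$ be the union of $D$ and the
deleted cells adjacent to it. Then $\wh D$ is a cell of $G$ with the same
neighbours as $D$, and $\Gamma[D]$ is a reduction of $G[\wh D]$. The map
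$D\mapsto\wh D$ preserves separated families.
\item If $Y\subseteq\V(\Gamma)$, then $\Gamma-Y$ is a reduction of $G-Y$. By
(R2), a reduction of $\Gamma$ is a reduction of $G$.
\end{enumerate}

We need a rooted form of Tutte's decomposition into $3$-connected pieces
\cite{Tut66}. For each cell $D$ of a graph $\Gamma$, choose a \emph{core}
$O_D\subseteq D$ as follows. If $|N(D)|\le1$, the core is a single vertex,
adjacent to $N(D)$ when $N(D)\ne\emptyset$. If $|N(D)|=2$, it is an
inclusion-minimal nonempty set such that every component of
$\Gamma[D\setminus O_D]$ is a cell of $\Gamma$. In both cases the components of
$\Gamma[D\setminus O_D]$ are cells, the \emph{children} of $D$, and each has a
neighbour in $O_D$.

The \emph{torso} $R_D$ is obtained from $\Gamma[O_D\cup N(D)]$ by making $N(D)$
a clique and making $N(D')$ a clique for each child $D'$. Put
\[
 \Gamma_D:=R_D[O_D],\qquad f_D:=\cf(\Gamma_D).
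\]
Thus $\Gamma_D$ is a reduction of $\Gamma[D]$. The \emph{hierarchy} generated
by a separated family $\T$ consists of the members of $\T$ and all their
descendants. Its cores partition $\bigcup\T$, and its antichains under
inclusion are separated.

\begin{lemma}\label{lem:hier}
Let $\D$ be the hierarchy generated by $\T$ in $\Gamma$, and let $D\in\D$.
\begin{enumerate}[\rm (i)]
\item If $|O_D|\ge2$, then $R_D$ is $3$-connected. If, in addition, $\T$ is the
set of components of $\Gamma$, then $\cf(R_D)\le\cf(\Gamma)$.
\item If $N(D)=\{a,b\}$, then some $ab$-path with interior in $D$ has at least
$f_D/2$ edges.
\item For $\ell>0$, a chain in $\D$ has at most $6\lambda(\Gamma)/\ell$ members
$D$ with $f_D\ge\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that a set $Z$ of at most two vertices separates $R_D$. Since
$N(D)$ is a clique, some component $K$ of $R_D-Z$ lies in $O_D$. Both vertices
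of $N(D)$ have a neighbour in $O_D$ in the torso, so $K\ne O_D$. The union of
$K$ and the children adjacent to it has all its neighbours in $Z$. Hence
$O_D\setminus K$ contradicts the minimality of $O_D$.

For the second assertion it suffices to show that, whenever $D'\in\D$ has two
neighbours, they are joined by a path in $\Gamma-D'$; then $\Gamma$ contains a
subdivision of each torso. We use induction, with $D$ now denoting the parent
of $D'$. If $|N(D)|\le1$, the two neighbours are adjacent. If $O_D=\{v\}$,
$N(D)=\{a,b\}$, and $N(D')=\{v,a\}$, go from $v$ to $b$ through
$D\setminus D'$, and then to $a$ outside $D$. If $R_D$ is $3$-connected, join
the two neighbours in $R_D$ without using the edge between them, and expand
this path.

(ii) We may assume that $f_D\ge3$. By Menger's theorem,
\begin{equation}\label{eq:half}
 \parbox{0.8\textwidth}{any two vertices of a $2$-connected graph are joined by
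 a path containing at least half the edges of a prescribed cycle.}
\end{equation}
Apply this in $R_D$ to a longest cycle of $\Gamma_D$, and expand the path.

(iii) For $a\in N(D)$, let $\alpha(D,a)$ be the largest number of vertices on a
path of $\Gamma[D]$ ending at a neighbour of $a$. If $N(D)\ne\emptyset$, let
$s(D)$ be the average of these one or two numbers. We claim that then
\begin{equation}\label{eq:height}
 s(D)\ge s(D')+f_D/4\qquad\text{for each child $D'$ of $D$.}
\end{equation}

First let $O_D=\{v\}$, so that $f_D=1$. If $N(D')=\{v\}$, then
$\alpha(D,a)\ge\alpha(D',v)+1$ for all $a\in N(D)$. If $N(D')=\{v,a\}$, write
$N(D)=\{a,b\}$, where possibly $b=a$. Then $\alpha(D,a)\ge\alpha(D',a)$ and
$\alpha(D,b)\ge\alpha(D',v)+1$. (When $b=a$, we use that $v$ is adjacent
to~$a$.)

Now let $R_D$ be $3$-connected, with $N(D)=\{a,b\}$. By symmetry we may assume
that $b\notin N(D')$. Take $u\in N(D')\cap O_D$. Choose a $ub$-path in $R_D-a$
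that, by \eqref{eq:half}, contains half the edges of a longest cycle of
$\Gamma_D$ if there is one. If its first edge joins the two vertices of
$N(D')$, delete its first vertex and call the next one $u$. The path has at
least $f_D/2$ vertices in $O_D$ and can be expanded without entering $D'$.
Therefore
\[
 \alpha(D,b)\ge\alpha(D',u)+f_D/2.
\]
Write $N(D')=\{u,v\}$, where possibly $v=u$. The $2$-connected graph $R_D-b$
has a $va$-path, possibly trivial, that does not use an edge $uv$. So
$\alpha(D,a)\ge\alpha(D',v)$, and \eqref{eq:height} follows.

If a chain has $h\ge1$ members with $f_D\ge\ell$, then
$\ell\le\lambda(\Gamma)$, and \eqref{eq:height} gives
$(h-2)\ell/4\le\lambda(\Gamma)$. Hence $h\le6\lambda(\Gamma)/\ell$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tough}}\label{sec:tough}

Put $s:=r-d+1$. We start from a cyclic polytope and let each added vertex see
$s$ facets.

\textbf{Adding one vertex.}
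A \emph{block} of a simplicial $d$-polytope $Q$ is a set of facets
\[
 F_i=J\cup\{x_{i-1},x_i\}\qquad(1\le i\le s),
\]
where $|J|=d-2$ and $x_0,\dots,x_s$ are distinct. The outer normals of all the
facets containing $J$ generate the extreme rays of a pointed three-dimensional
cone. Those of $F_1,\dots,F_s$ form a proper interval in the cyclic order of
these rays. Hence some vector $u$ has positive inner product with the normals
in this interval and negative inner product with the remaining ones. Take $y$
in the relative interior of $J$, and put $p:=y+\varepsilon u$ for a small
$\varepsilon>0$. Then $p$ lies on no facet hyperplane, and exactly
$F_1,\dots,F_s$ are visible from $p$.

Every vertex or edge of $F_i$ lies in a nonvisible facet. Indeed, if it omits
some $w\in J$, it lies in the other facet through the ridge
$F_i\setminus\{w\}$. Otherwise it equals $J$, since $d\ge4$. By (P2),
$\conv(Q\cup\{p\})$ is simplicial and keeps all facets outside the block. Its
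graph is $G(Q)$ together with a new vertex adjacent to the $r$ vertices of
$J\cup\{x_0,\dots,x_s\}$.

\textbf{The construction.}
Let $Q$ be the cyclic $d$-polytope on $S=\{1,\dots,m\}$. Its graph is complete.
By Gale's evenness condition \cite[Sec.~4.7]{Gru03}, a union of $k$ disjoint
pairs $\{i,i+1\}\subseteq\{2,\dots,m-1\}$ is a facet if $d$ is even. If $d$ is
odd, it becomes a facet on adding either $1$ or $m$. This gives
$(d-2k+1)m^k/k!+O(m^{k-1})$ facets.

Fixing everything except the last pair divides these facets into $O(m^{k-1})$
sequences. Cut each sequence into blocks, discarding fewer than $s$ facets from
it. We obtain $t(m)=(m/\gamma)^k+O(m^{k-1})$ blocks, no two sharing a facet.

Given a large $n$, take the least $m$ with $m+t(m)\ge n$, so that
$m=(\gamma+o(1))n^{1/k}$. Add one vertex for each of $n-m$ blocks in turn; the
blocks not yet used survive each step. Let $T$ be the set of added vertices and
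$P$ the resulting polytope. Then (ii) holds. Since $S$ is a clique with more
than $r$ vertices, (i) follows from (ii). Deleting $S$ gives (iii).

\textbf{The lower bound.}
Let $P$ be an $r$-connected simplicial $d$-polytope with graph $G$, and let $X$
separate $G$. After a small perturbation, the vertices are in general position.
If $|X|=d$, then $c(G-X)\le2$ by (P1). So let $|X|>d$, and put $P_X:=\conv X$.

For a component $K$ of $G-X$, let $\mathcal F_K$ be the set of facets of $P_X$
visible from some vertex of $K$. The sets $\mathcal F_K$ are disjoint by (P1).
If $u\in X$ is adjacent to $v\in K$, then the edge $uv$ misses the interior of
$P_X$, so some facet through $u$ is visible from $v$. The facets in
$\mathcal F_K$ therefore cover $N(K)$, which has at least $r$ vertices.

The set $\mathcal F_K$ is connected in the dual graph of $P_X$. To see this,
note that the vertices and edges of $K$ form a connected point set disjoint
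from $P_X$. The facets visible from any one of its points form a nonempty
subset of $\mathcal F_K$, which is connected by (P1) applied to the polar
polytope. As visibility is an open condition, the union of these subsets is
connected.

A connected set of $t$ facets covers at most $d+t-1$ vertices, so
$|\mathcal F_K|\ge s$. By (P3),
\[
 c(G-X)\le\min\bigl\{n,\ (|X|/\gamma)^k+O(|X|^{k-1})\bigr\}.
\]
Use the first bound if $|X|\ge\gamma n^{1/k}$, and the second otherwise. In
both cases $|X|/c(G-X)\ge(\gamma-o(1))n^{1/k-1}$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

As in \cite{JacWor93,CheYu02}, the proof is an induction over $3$-connected
pieces. We first show that a $3$-connected graph splits into pieces of smaller
circumference, where lowering the circumference by a factor $g$ requires
deleting only $g^{O(1)}$ vertices. In a general graph the number of pieces is
unbounded. In a polytope we control it with a weighted count of the faces on
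their boundaries.

\subsection{Splitting a $3$-connected graph}

A graph is \emph{$m$-degenerate} if each of its nonempty subgraphs has a vertex
of degree at most $m$.

\begin{proposition}\label{prop:split}
There is an absolute constant $B\ge2$ with the following property. Let $R$ be
$3$-connected, let $A$ be a set of two of its vertices, and let $f\ge\cf(R)$.
Put $\ell_j:=9f/2^j$. For each integer $j\ge0$ with $\ell_j\ge1$, there are a
set $X_j\subseteq\V(R)\setminus A$, a reduction $R_j$ of $R-A-X_j$, and a
separated family $\T_j$ of cells of $R_j$, such that
\begin{enumerate}[\rm (i)]
\item $\lambda(R_j[D])\le\ell_j$ and $\cf(R_j[D])\le f/2$ for all $D\in\T_j$;
\item $|X_j|\le B^{j+1}$;
\item all but at most $f^B$ vertices of $R$ lie in a cell of some $\T_j$; and
\item $R[X_j]$ is $(B2^j)$-degenerate.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{The process.}
Let $Z$ be a longest cycle of $R$, and let $E_0$ be $Z$ with one edge removed.
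We maintain a graph $Q$, disjoint paths $E_0,E_1,\dots$ in $Q$ called
\emph{strands}, and sets $X\subseteq W\subseteq\V(Q)$. The set $W$ always
consists of $A$ and the vertices of the strands. Initially $Q=R$, $X=A$, and
the only strand is $E_0$.

At \emph{level} $j=0,1,\dots$, repeat the following steps for as long as one
applies, always preferring the first.
\begin{enumerate}[(a)]
\item If a cell of $Q-X$ is disjoint from $W$, delete it from $Q$. If it had
two neighbours in $Q-X$, make them adjacent.
\item If a component $K$ of $Q-W$ has $\lambda(K)>\ell_j/2$, choose
$w\in N(K)\setminus X$ on the most recent strand that meets $N(K)\setminus X$.
Apply Lemma~\ref{lem:ear} to $Q-X$, $W\setminus X$, $K$, and $w$. The interior
of the resulting path becomes the next strand $E_i$, and we put $K_i:=K$. Call
$w$ the \emph{first foot} of $E_i$, and the other end of the path its
\emph{second foot}. Add both feet to $X$.
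\end{enumerate}
No vertex is a foot twice, and a strand created at level $j$ has at least
$\ell_j/200$ vertices. We assign level $0$ to $E_0$ and put $K_0:=R$.

If $Q'$ is an earlier state of $Q$, then $Q'$ contains a subdivision of $Q$
whose subdividing vertices never belong to $W$. Also, $Q-X$ is a reduction of
$Q'-X$ by (R3). Neither step increases $\lambda(Q-W)$, and
$\lambda(R)\le\ell_0$ by Lemma~\ref{lem:eight}. Hence $\lambda(Q-W)\le\ell_j$
throughout level $j$. After the last level with $\ell_j\ge1$, we have
$\V(Q)=W$.

Let $Q^j$ be the graph at the start of level $j$, and let $X_j$ be the set of
feet chosen at levels $0,\dots,j$. Put $R_j:=Q^j-A-X_j$. Let $\T_j$ consist of
the components of the subgraph of $Q^j$ induced by the vertices deleted during
level $j$. By the previous paragraph, $R_j$ is a reduction of $R-A-X_j$, and
$\T_j$ is a separated family of cells of $R_j$.

\medskip
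(i) \textbf{The cells.}
The members of $\T_j$ avoid $W$, which gives the bound on $\lambda$. A cycle in
one of them expands to a cycle $Z'$ of $R$ disjoint from $Z$. We use a standard
averaging argument (see, for example, \cite[Sec.~2]{SegVer26}). Take three
disjoint paths between $Z$ and $Z'$. Any two of them form a cycle with the arcs
of $Z$ and $Z'$ that contain the ends of the third. These three cycles have
total length at least $2|Z|+2|Z'|$ and at most $3|Z|$. So $|Z'|\le f/2$.

\medskip
\textbf{The tree of strands.}
The strands, together with the edges joining them to their first feet, form a
tree $H$ of maximum degree at most three. The \emph{parent} of $E_i$ is the
strand $E_p$ containing its first foot. We claim that
$\V(K_i)\subseteq\V(K_p)$, and that every strand meeting $N(K_i)\setminus X$
when $E_i$ is chosen is an ancestor of $E_i$.

This is clear if $p=0$. Otherwise consider the moment when $E_p$ is chosen. The
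expansion of $K_i$ in the graph at that moment is connected to $E_p$ outside
$W$, so it lies in $K_p$. Likewise, a vertex of $N(K_i)\setminus X$ on a strand
older than $E_p$ belongs to $N(K_p)\setminus X$ at that moment. The claim
follows by induction.

In particular, the second foot of a strand lies on one of its ancestors.
Moreover, a path on the vertices of $E_h$ and its descendants expands to a path
in $K_h$. Therefore
\begin{equation}\label{eq:local}
 \parbox{0.8\textwidth}{if $E_h$ has level $i$, then every path of $Q$ on the
 vertices of $E_h$ and its descendants has at most $\ell_i$ vertices.}
\end{equation}

\medskip
(ii), (iii) \textbf{Counting strands.}
Fix a strand $E_h$ of level $i$, and suppose that $t$ strands of level $j$ have
their second foot on $E_h$. Take the subtree of $H$ formed by $E_h$ and its
descendants, rooted in $E_h$. To each of the $t$ strands attach a new leaf that
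stands for its second foot. Lemma~\ref{lem:pair} gives $\lfloor t/2\rfloor$
disjoint paths between new leaves, each containing the whole strand at one of
its ends.

Follow each path from that end until it first reaches $E_h$ or its other leaf,
and replace leaves by the feet they stand for. A path of the tree can enter
$E_h$ only at a first foot, and no vertex is a foot twice. So we obtain
$\lfloor t/2\rfloor$ disjoint paths that meet $E_h$ exactly in their two ends.
By Lemma~\ref{lem:chords} and \eqref{eq:local},
$\lfloor t/2\rfloor^{1/3}\ell_j/200\le\ell_i$. Thus
\begin{equation}\label{eq:branch}
 t\le3\cdot200^3\cdot8^{j-i}.
\end{equation}

Next consider a sequence of $m$ strands created at level $j$, each but the last
having its second foot on the next. We build a path that starts on the first.
On reaching a strand of the sequence, walk to its farther end. That end is
adjacent to a foot. If it is the second foot, step directly to the next strand.
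If it is the first, climb $H$ to the next strand, which is an ancestor. We only
ever move to older strands, so this is a path. It has at least $m\ell_j/400$
vertices, and \eqref{eq:local} gives $m\le400$.

Let $n_j$ be the number of strands created at level $j$. Following second feet
from any of them leads, within $400$ steps, to $E_0$ or to a strand of smaller
level. By \eqref{eq:branch}, there is an absolute constant $B_0$ with
\[
 n_j\le B_0\Bigl(8^j+\sum_{i<j}8^{j-i}n_i\Bigr).
\]
Induction gives $1+\sum_{i\le j}8^{-i}n_i\le(1+B_0)^{j+1}$. Since
$|X_j|=2\sum_{i\le j}n_i$, part (ii) holds for large $B$. The vertices in no
cell are those of the final set $W$. Each strand has at most $9f$ vertices,
each level satisfies $2^j\le9f$, and $f\ge3$. So (iii) holds for large $B$.

Part (iv) is proved in Appendix~\ref{app:deg}.
\end{proof}

\subsection{The boundary weight of a region}

A \emph{region} is a pair $(P,C)$, where $P$ is a $d$-polytope and $C$ is a set
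of vertices such that every vertex outside $C$ is free. A \emph{port} of the
region is a set $I$ of vertices outside $C$ such that $I\cup\{v\}$ is a face
for some $v\in C$. Such a face is a simplex, so subsets of ports are ports.
Define
\[
 \beta(C):=\sum_{I\text{ a port}}6^{|I|}.
\]
The empty port shows that $\beta(C)\ge1$ if $C\ne\emptyset$. Equality holds
when $C$ is the whole vertex set.

A subset $C'\subseteq C$ becomes a region once the vertices of $C\setminus C'$
are pulled, and $\beta(C')$ refers to that region. If $C'$ is a cell of
$G(P)[C]$, we pull its neighbours first; the order is otherwise arbitrary. The
graph induced by $C'$ does not change, so we simply write $G[C']$ for it.

Let $\psi(m)$ be the maximum of $\sum6^{|F|}$, where $F$ runs over the faces of
a simplicial $d$-polytope that lie in a given set of at most $m$ vertices.

\begin{lemma}\label{lem:delete}
Let $(P,C)$ be a region, and let $X\subseteq C$.
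\begin{enumerate}[\rm (i)]
\item $\beta(C\setminus X)\le\psi(|X|)\,\beta(C)$.
\item If $P$ is simplicial and $G[X]$ is $m$-degenerate, then
$\beta(C\setminus X)\le(1+6|X|\psi(m))\,\beta(C)$.
\item $\psi(m)\le14\cdot7^{98m/g}(g/2)^k$ for all $m\ge0$ and $g\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $P'$ be obtained by pulling $X$, and let $I$ be a port of
$(P',C\setminus X)$. Then $I\setminus X$ is a port of $(P,C)$, and $I\cap X$ is
a face of $P'$. So $\beta(C\setminus X)\le\beta(C)\sum6^{|F|}$, where $F$ runs
over the faces of $P'$ inside $X$. These faces are simplices. They survive when
we pull all the other vertices, which makes the polytope simplicial.

(ii) Order $X$ so that each vertex has at most $m$ later neighbours, and group
the nonempty faces $F$ by their first vertex.

(iii) For $g<98$, use $\psi(m)\le7^m$. Let $g\ge98$, and let $Y$ be a set of at
most $m$ vertices of a simplicial polytope in general position. If $|Y|>d$, the
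faces inside $Y$ are faces of the simplicial $d$-polytope $\conv Y$. The
subsets of a facet contribute $7^d\le7\cdot49^k$. By (P3), or trivially if
$|Y|\le d$, the sum is at most
\[
 14\cdot49^k\sum_{i\le k}\binom{|Y|}{i}
 \le14\cdot49^k\Bigl(\frac g{98}\Bigr)^k\Bigl(1+\frac{98}g\Bigr)^m
 \le14\,e^{98m/g}(g/2)^k.\qedhere
\]
\end{proof}

The next lemma is the geometric heart of the proof. It rests on the fact that
cells sharing a port with $d-2$ vertices are strung along one cycle. Put
\[
 M:=2000\,d\,(7/6)^d.
\]

\begin{lemma}\label{lem:count}
Let $(P,C)$ be a region, let $\Gamma$ be a reduction of $G[C]$ with
$\lambda(\Gamma)\le\Lambda$, and let $\D$ be a hierarchy in $\Gamma$. Then, for
every $\ell>0$,
\[
 \sum_{D\in\D,\ f_D\ge\ell}\beta(\wh D)\le M(\Lambda/\ell)^2\beta(C).
\]
\end{lemma}

\begin{proof}
We may assume that $\ell\le\Lambda$. By Lemma~\ref{lem:hier}(iii), the cells in
the sum fall into at most $6\Lambda/\ell$ antichains. Fix one of them,
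$\mathcal A$. For $D\in\mathcal A$, let $\Pi_D$ be the set of ports $I$ of
$(P,C)$ such that $I\cup\{v\}$ is a face of $P$ for some $v\in\wh D$.

\textbf{The ports of a cell.}
Let $P_D$ be obtained from $P$ by pulling $N(D)$. Take a face of $P_D$ that
meets $\wh D$. Its vertices outside $C\setminus N(D)$ are free, so removing
them leaves a face. That face has a connected graph, and hence lies in $\wh D$.
Therefore
\begin{equation}\label{eq:face}
 \text{no face of $P_D$ meets both $\wh D$ and
 $C\setminus(\wh D\cup N(D))$.}
\end{equation}
Further pulling preserves this property. So each port of the region $\wh D$ is
the union of a member of $\Pi_D$ and a subset of $N(D)$, and
\begin{equation}\label{eq:Pi}
 \beta(\wh D)\le49\sum_{I\in\Pi_D}6^{|I|}.
\end{equation}

\textbf{Shared ports.}
A port of size $d-1$ is a ridge, so it lies in at most two of the sets $\Pi_D$.
Suppose that $I\in\Pi_D\cap\Pi_{D'}$ with $D\ne D'$ and $|I|\le d-2$. We claim
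that $I$ is contained in a member of $\Pi_D$ of size $d-2$.

Fix $a\in N(D)$; if $N(D)$ is empty, ignore the conditions on $a$ below.
Consider the facets of $P_D$ that contain $I$ and avoid $a$. In the polar
polytope they are the vertices of the face dual to $I$ that lie in an open
halfspace. By (P1), they form a connected set in the dual graph.

There are faces $I\cup\{v\}$ and $I\cup\{v'\}$ of $P_D$ with $v\in\wh D$ and
$v'\in\wh{D'}$, and each lies in a facet avoiding $a$. The first of these
facets meets $\wh D$. The second does not, by \eqref{eq:face}. So our set
contains adjacent facets $F,F'$ of which only $F$ meets $\wh D$. The ridge
$F\cap F'$ has at least $d-1$ vertices, and by \eqref{eq:face} at most one of
them lies in $C$. Choose $J$ with $I\subseteq J\subseteq(F\cap F')\setminus C$
and $|J|=d-2$. The vertices of $J$ are free, so $J\cup\{u\}$ is a face of $P_D$
for any $u\in F\cap\wh D$. It avoids $N(D)$ and is thus a face of $P$. This
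proves the claim.

Let $z$ be the number of pairs $(J,D)$ with $D\in\mathcal A$, $J\in\Pi_D$, and
$|J|=d-2$. We have shown that
\begin{equation}\label{eq:shared}
 \sum_{D\in\mathcal A}\sum_{I\in\Pi_D}6^{|I|}\le2\beta(C)+7^{d-2}z.
\end{equation}

\textbf{Links.}
Let $J$ be a port of $(P,C)$ of size $d-2$. Its vertices are free, so the
facets through $J$ are the sets $J\cup\{x,y\}$, where $xy$ runs over the edges
of a cycle of $G(P)$. Call the maximal subpaths of this cycle inside $C$ the
\emph{arcs} of $J$. If the whole cycle lies in $C$, delete one edge to obtain a
single arc. Otherwise orient the cycle. Each arc is then followed by its own
vertex $y\notin C$, and $J\cup\{y\}$ is a port. If $p_i$ denotes the number of
ports of size $i$, the total number of arcs is therefore at most
\[
 p_{d-2}+(d-1)p_{d-1}\le d\,6^{2-d}\beta(C).
\]

If $J\in\Pi_D$, then an arc of $J$ meets $\wh D$. Fix an arc. At most two of
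the cells $\wh D$ with $D\in\mathcal A$ contain one of its ends. It crosses any
other such cell that it meets exactly once, from one vertex of $N(D)$ to the
other. Pass to the corresponding path of $\Gamma$ by (R1), and replace each
crossing by the path from Lemma~\ref{lem:hier}(ii). Since $\mathcal A$ is
separated, the result is a path of $\Gamma$, with at least $\ell/2$ edges for
each crossing. So the arc meets at most $2+2\Lambda/\ell\le4\Lambda/\ell$ of
the cells, and
\[
 z\le4d\,6^{2-d}(\Lambda/\ell)\beta(C).
\]
With \eqref{eq:Pi} and \eqref{eq:shared}, this gives
$\sum_{D\in\mathcal A}\beta(\wh D)\le294\,d\,(7/6)^d(\Lambda/\ell)\beta(C)$.
Summing over the antichains completes the proof.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{prop:induction}
There is an absolute constant $\kappa_0$ with the following property. Let
$(P,C)$ be a region, and let $\Gamma$ be a nonempty reduction of $G[C]$. Put
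$q:=k+\kappa_0$ if $P$ is required to be simplicial, and $q:=\kappa_0k$ if $P$
is arbitrary. Then
\[
 |\V(\Gamma)|\le2M\,\lambda(\Gamma)^2\cf(\Gamma)^q\,\beta(C).
\]
\end{proposition}

\begin{proof}
Put $\Lambda:=\lambda(\Gamma)$ and $f:=\cf(\Gamma)$. We prove each version by
induction on $f$; recall that pulling keeps a polytope simplicial. Let $\D$ be
the hierarchy generated by the components of $\Gamma$. Lemma~\ref{lem:count}
with $\ell=1$ gives
\begin{equation}\label{eq:cells}
 |\D|\le M\Lambda^2\beta(C).
\end{equation}
If $f=1$, every core is a single vertex by Lemma~\ref{lem:hier}(i), and we are
done. So let $f\ge3$.

\textbf{The pieces.}
For each $D\in\D$ with $|O_D|\ge2$, Lemma~\ref{lem:hier}(i) allows us to apply
Proposition~\ref{prop:split} to $R_D$, $A=N(D)$, and $f$. Each resulting graph
$R_j$ is a reduction of $\Gamma_D-X_j$, and hence of $G[\wh D\setminus X_j]$.
We call the members $E$ of the hierarchy generated by $\T_j$ in $R_j$ the
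\emph{pieces} belonging to $(D,j)$. For a piece $E$, the symbols $O_E$,
$\Gamma_E$, and $f_E$ refer to $R_j$, and $\wh E$ is taken in the region
$\wh D\setminus X_j$.

The graph $\Gamma_E$ is a reduction of $R_j[E]$, and so of $G[\wh E]$. By (R1)
and Proposition~\ref{prop:split}(i),
\begin{equation}\label{eq:drop}
 \lambda(\Gamma_E)\le9f,\qquad f_E\le\min\{f/2,\ \ell_j,\ f_D\}.
\end{equation}
The induction hypothesis gives
\begin{equation}\label{eq:piece}
 |O_E|\le2M(9f)^2f_E^{\,q}\,\beta(\wh E).
\end{equation}
We take $\kappa_0\ge B$. By Proposition~\ref{prop:split}(iii) and
\eqref{eq:cells}, at most $M\Lambda^2f^q\beta(C)$ vertices of $\Gamma$ lie in
the core of no piece.

\textbf{Pieces of a given circumference.}
For $g=2,4,8,\dots$, let $\mathcal E_g$ be the set of pieces with
$f/(2g)<f_E\le f/g$. By \eqref{eq:drop}, every piece lies in one of these sets.
If a piece in $\mathcal E_g$ belongs to $(D,j)$, then $f_D>f/(2g)$ and
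$2^j<18g$. Let $\Psi_g$ be the largest value of
$\beta(\wh D\setminus X_j)/\beta(\wh D)$ over such pairs $(D,j)$, or zero if
there are none.

Apply Lemma~\ref{lem:count} with $\ell=f/(2g)$, first in each $R_j$, where
$\lambda(R_j)\le9f$, and then in $\Gamma$. There are at most $18g$ relevant
values of $j$, so
\begin{equation}\label{eq:sum}
 \sum_{E\in\mathcal E_g}\beta(\wh E)
 \le18g\cdot M(18g)^2\cdot\Psi_g\cdot M(2g\Lambda/f)^2\beta(C).
\end{equation}

\textbf{The choice of exponent.}
In this paragraph $B_1,\dots,B_4\ge1$ are absolute constants. Since $2^j<18g$
and $g\ge2$, Proposition~\ref{prop:split}(ii) gives $|X_j|\le g^{B_1}$. Since
$(7/6)^4<2$, we have $M^2\le B_22^k$. Use Lemma~\ref{lem:delete}(i), and then
part (iii) of that lemma with both parameters equal to $g^{B_1}$. We obtain
\[
 M^2\Psi_g\le B_22^k\psi(g^{B_1})\le B_3\,g^{B_1k}.
\]
If $P$ is simplicial, we use instead that $G[X_j]$ is $(18Bg)$-degenerate, by
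Proposition~\ref{prop:split}(iv). Lemma~\ref{lem:delete}(ii) and (iii) then
give
\[
 M^2\Psi_g\le B_22^k\cdot7g^{B_1}\psi(18Bg)\le B_4\,g^{k+B_1}.
\]
In either case, a sufficiently large absolute constant $\kappa_0$ ensures that
\[
 81\cdot4\cdot18^3\,g^5M^2\Psi_g\le g^{q-2}\qquad\text{for all $g\ge2$.}
\]

Now \eqref{eq:piece} and \eqref{eq:sum} yield
$\sum_{E\in\mathcal E_g}|O_E|\le2M\Lambda^2f^q\beta(C)/g^2$. As
$\sum_g g^{-2}=1/3$,
\[
 |\V(\Gamma)|\le\bigl(1+\tfrac23\bigr)M\Lambda^2f^q\beta(C).\qedhere
\]
\end{proof}

\textbf{Conclusion.}
Apply Proposition~\ref{prop:induction} with $C$ the whole vertex set of $P$ and
$\Gamma=G(P)$. Put $f:=\cf(G(P))$. Then $\beta(C)=1$, and
$\lambda(G(P))\le9f$ by (P1) and Lemma~\ref{lem:eight}. Hence
$n\le162Mf^{q+2}$. Since $M^2\le B_22^k$, a large absolute constant $\kappa$
gives $n\le(2f)^{k+\kappa}$ for simplicial $P$, and $n\le(2f)^{\kappa k}$ in
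general. This proves Theorem~\ref{thm:main}. \qed

\section{Declaration on the use of generative AI}

This paper was written by the AI system Claude. Its proofs have not been
refereed or checked by machine.

\appendix
\section{Degeneracy of the deleted sets}\label{app:deg}

\begin{proof}[Proof of Proposition~\ref{prop:split}(iv)]
We work in the final graph $Q$ of the process. It contains $R[X_j]$ and
satisfies $\lambda(Q)\le9f$. Let $Y\subseteq X_j$ be such that $R[Y]$ has
minimum degree $\delta\ge32$, and put $m:=|Y|$. We must show that
$\delta=O(2^j)$. Call a path \emph{long} if it contains a whole strand created
at a level at most $j$. A long path has at least $\ell_j/200$ vertices.

\textbf{Ordering the strands.}
We use an $st$-numbering in the sense of \cite{LEC67}. Order the vertices of
$E_0$ along that path. Insert each later strand immediately after the smaller
of its feet, beginning with the end adjacent to that foot. Then each strand,
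extended by its two feet, is monotone. After reversing the order if necessary,
at least $m/2$ vertices $y\in Y$ are the smaller foot of a strand $E_y$.

Colour the strands with two colours so that each differs from the strand
carrying its smaller foot. One colour class yields a set $Y'\subseteq Y$ of at
least $m/4$ smaller feet such that $z\notin E_y$ for all $y,z\in Y'$.

\textbf{Long paths with ends in $Y$.}
The strands and the edges to their larger feet form a tree. Root it at the
largest vertex of $E_0$, so that paths towards the root are increasing. For
each $y\in Y'$, attach to the smallest vertex of $E_y$ a new leaf that stands
for $y$. The maximum degree is at most three. Lemma~\ref{lem:pair} gives at
least $m/8-1\ge3m/32$ disjoint long paths between new leaves.

Consider one of them, with leaves standing for $y<z$. All its interior vertices
are larger than $y$. If $z$ is not among them, we obtain a long $yz$-path in
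$Q$. If it is, then $z$ lies on the branch ascending from $y$, beyond $E_y$.
Stopping at $z$ again gives a long $yz$-path.

These paths have distinct ends and disjoint interiors. So two of them can meet
only in $Y$, and each vertex of $Y$ lies on at most two. Discard those with
more than $32$ interior vertices in $Y$. At least $m/16$ paths remain.

\textbf{Joining the paths.}
Initially call every vertex of $Y$ a \emph{connector}. For as long as possible,
discard either a connector adjacent in $R[Y]$ to fewer than $\delta/100$ ends
of remaining paths, or a path with an end adjacent to fewer than $\delta/2$
remaining connectors. Discarding connectors destroys at most $m\delta/100$
adjacencies between connectors and ends. Each discarded path accounts for more
than $\delta/2$ of these. So at most $m/50$ paths are discarded, and some
remain.

Suppose that we have built a path from $t$ remaining long paths, joined by
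$t-1$ connectors, where $1\le t<\delta/14000$. It has fewer than $35t$ vertices
in $Y$, so we can append an unused connector. The enlarged path meets at most
$70t<\delta/200$ of the long paths. The new connector is adjacent to ends of at
least $\delta/200$ of them, so we can append another long path.

Thus $Q$ has a path containing at least $\delta/14000$ disjoint long paths.
Hence
\[
 \frac{\delta}{14000}\cdot\frac{\ell_j}{200}\le9f,
\]
that is, $\delta\le2.8\cdot10^6\cdot2^j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BonLoc81} J.~A. Bondy and S.~C. Locke, Relative lengths of paths and
cycles in 3-connected graphs, \emph{Discrete Math.} 33 (1981), 111--122.

\bibitem{CheYu02} G.~Chen and X.~Yu, Long cycles in 3-connected graphs,
\emph{J. Combin. Theory Ser. B} 86 (2002), 80--99.

\bibitem{ChuNev21} M.~Chudnovsky and E.~Nevo, Stable sets in flag spheres,
arXiv:2110.14394.

\bibitem{DeL26} J.~A. De~Loera, E.~X. Fang, J.~Lu, T.~Wei, and H.~Zheng, Sharp
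bounds on the independence number of simplicial spheres, arXiv:2608.05568.

\bibitem{Gru03} B.~Gr\"unbaum, \emph{Convex Polytopes}, 2nd ed., Springer,
2003.

\bibitem{GruWal73} B.~Gr\"unbaum and H.~Walther, Shortness exponents of
families of graphs, \emph{J. Combin. Theory Ser. A} 14 (1973), 364--385.

\bibitem{JacWor93} B.~Jackson and N.~C. Wormald, Longest cycles in 3-connected
graphs of bounded maximum degree, in \emph{Graphs, Matrices, and Designs},
Dekker, 1993, 237--254.

\bibitem{Kle64} V.~Klee, A property of $d$-polyhedral graphs, \emph{J. Math.
Mech.} 13 (1964), 1039--1042.

\bibitem{LEC67} A.~Lempel, S.~Even, and I.~Cederbaum, An algorithm for
planarity testing of graphs, in \emph{Theory of Graphs (Rome, 1966)}, Gordon
and Breach, 1967, 215--232.

\bibitem{McM70} P.~McMullen, The maximum numbers of faces of a convex polytope,
\emph{Mathematika} 17 (1970), 179--184.

\bibitem{MooMos63} J.~W. Moon and L.~Moser, Simple paths on polyhedra,
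\emph{Pacific J. Math.} 13 (1963), 629--631.

\bibitem{Pin26} G.~Pineda-Villavicencio, Connectivity, toughness, and
hamiltonicity of simplicial polytopes, arXiv:2610.12836.

\bibitem{SegVer26} L.~Segal and J.~Verstraete, Polynomial length cycles in
tough graphs, arXiv:2609.16398.

\bibitem{Tut56} W.~T. Tutte, A theorem on planar graphs, \emph{Trans. Amer.
Math. Soc.} 82 (1956), 99--116.

\bibitem{Tut66} W.~T. Tutte, \emph{Connectivity in Graphs}, University of
Toronto Press, 1966.

\end{thebibliography}
\end{document}
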